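\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=2.3cm]{geometry}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\def\k{\Bbbk}
\def\P{\mathbb P}
\def\C{\mathbb C}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\T{\mathbb T}
\def\OO{\mathcal O}
\def\EE{\mathcal E}
\def\WW{\mathcal W}
\def\m{\mathfrak m}
\DeclareMathOperator{\Cr}{Cr}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\chr}{char}
\newcommand{\id}{\mathrm{id}}
\newcommand{\alg}{\mathrm{alg}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
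\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{The kernel of the motivic invariant of Cremona transformations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Cremona group of rank three over an algebraically closed field, or over $\R$, is generated by pseudo-regularizable maps. Hence $\Cr_n(\C)$ is generated by such maps exactly when $n\le 3$. More generally, these maps generate the whole kernel of the motivic invariant of Lin and Shinder in rank three over every infinite perfect field, in rank four over $\C$, and in every rank in characteristic zero after adding one variable.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\k$ be a field and let $\Cr_n(\k)=\Bir(\P^n_\k)$. Lin and Shinder found a motivic obstruction to writing a Cremona transformation as a product of pseudo-automorphisms of birational models. The subject of this paper is the converse: we construct such products when the obstruction vanishes.

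\subsection{Generating sets of Cremona groups}

An element of $\Cr_n(\k)$ is \emph{pseudo-regularizable} if it is birationally conjugate to an isomorphism in codimension one of some variety, not required to be complete \cite[Definition 4.1]{LS}. Linear maps and maps of finite order are examples. We write $N_n(\k)$ for the normal subgroup generated by the pseudo-regularizable elements. The Noether--Castelnuovo theorem gives $N_2(\k)=\Cr_2(\k)$ for algebraically closed $\k$. In higher rank the following is known.

\begin{theorem}[Lin--Shinder {\cite[Theorem 1.2]{LS}, \cite[Theorem 1.2]{LS2}}]\label{thm:LS}
We have $N_n(\k)\ne\Cr_n(\k)$ if $n=3$ and $\k$ is a number field or a function field over a number field, a finite field or an algebraically closed field; if $n\ge4$ and $\chr\k=0$; and if $n\ge5$ and $\k$ is infinite.
\end{theorem}

The obstruction behind this theorem is the homomorphism
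\[
c:\Cr_n(\k)\to\Z[\Bir_{n-1}/\k],
\]
which sends $\phi$ to the sum of the birational classes of the divisors contracted by $\phi^{-1}$, minus the corresponding sum for $\phi$. It vanishes on $N_n(\k)$ \cite[Lemmas 2.2 and 4.3]{LS}, and it is nonzero in the cases above. It vanishes identically on $\Cr_3(\C)$, and the case $n=3$, $\k=\C$ is left open in \cite{LS,LS2}. Our main result settles this case. The answer is the opposite of the one in higher rank.

\begin{theorem}\label{thm:main}
\hfill
\begin{enumerate}
\item If $\k$ is algebraically closed, of any characteristic, or if $\k=\R$, then $\Cr_3(\k)$ is generated by pseudo-regularizable elements.
\item Let $\chr\k=0$ and $n\ge1$. Then $\Cr_n(\k)$ is generated by pseudo-regularizable elements if and only if $c$ vanishes on $\Cr_n(\k)$. For algebraically closed $\k$ this happens if and only if $n\le3$.
\end{enumerate}
\end{theorem}

\subsection{The kernel of the motivic invariant}

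Theorem \ref{thm:main} comes from a statement about individual maps, which also measures the failure of generation in Theorem \ref{thm:LS}.

\begin{theorem}\label{thm:kernel}
Let $\k$ be an infinite perfect field. Assume that $\chr\k=0$ or $n\le3$.
\begin{enumerate}
\item Suppose that $n\le3$, or that $n=4$ and $\k$ is algebraically closed. Then
\[
N_n(\k)=\Ker(c).
\]
More precisely, every element of $\Ker(c)$ is a product of involutions and one pseudo-regularizable element.
\item The group $\Cr_n(\k)/N_n(\k)$ is abelian.
\item If $\chr\k=0$, $\phi\in\Cr_n(\k)$ and $c(\phi)=0$, then $\phi\times\id_{\P^1}\in N_{n+1}(\k)$.
\end{enumerate}
\end{theorem}

The proof has two parts. In Section \ref{sec:reduction} we multiply $\phi$ by involutions until, up to isomorphism in codimension one, it blows up and blows down only distinct subvarieties of $\P^n$ of codimension two. If the two collections are birational, we would like to carry one onto the other by a further map $\kappa$. The difficulty is that $\kappa$ has exceptional divisors of its own. In Section \ref{sec:mutations} we construct a group of pseudo-regularizable maps which is transitive on such collections, and whose exceptional divisors all belong to one family of valuations centered at a single point $p$. We can make $\phi$ tangent to the identity at $p$ to high order. Then $\phi$ fixes all these valuations, and $\kappa\phi$ is pseudo-regularizable.

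We do not treat finite or imperfect fields, and we do not prove that $N_n(\k)=\Ker(c)$ beyond the range of Theorem \ref{thm:kernel}(1); see Remark \ref{rem:limits}. We make no claim about generation by \emph{regularizable} elements, which is the subject of \cite[Remark 4.6(ii)]{LS}.

\subsection{Relation to other work}

\subsubsection{Quotients of Cremona groups}
Homomorphisms defined through Sarkisov links were constructed in \cite{BLZ,BSY}. Genevois, Lonjou and Urech \cite{GLU} refined $c$ by recording Cremona equivalence classes of divisors, and asked whether the refinement carries more information. For the Cremona groups in Theorem \ref{thm:kernel}(1) it does not (Corollary \ref{cor:quotient}). In rank two over a perfect field, Lamy and Schneider proved generation by involutions \cite{LaS}.

\subsubsection{Pseudo-automorphisms}
We study pseudo-regularization through the action on divisorial valuations, following Cantat--Cornulier \cite{CC} and Lonjou--Urech \cite{LU}. Our group of pseudo-regularizable maps is inspired by Blanc's groups of pseudo-automorphisms fixing a cubic hypersurface pointwise \cite{Bl}. It is built from mutations of a torus, as in Gross--Hacking--Keel \cite{GHK}, and it acts on valuations in the manner of Houghton's groups \cite{Ho}.

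\subsubsection{Moving subvarieties}
Birational subvarieties of $\P^n$ of codimension at least two are Cremona equivalent \cite{MP,Me}. Lemma \ref{lem:transitive} is a version of this for mutations, and it also changes one coordinate at a time. Proposition \ref{prop:blowup} refines the fact that smooth blow ups preserve uniform rationality \cite{BB}.

\subsection{Notation and conventions}

From now on $\k$ is infinite and perfect and $n\ge2$; the theorems are trivial for $n=1$. Put $P=\P^n_\k$, $K=\k(P)$ and $G=\Cr_n(\k)$. A \emph{general} element of an affine space or of a connected linear group is a $\k$-point of a suitable dense open subset. An open subset is \emph{big} if its complement has codimension at least two. Points need not be closed.

Let $T\subset N_n(\k)$ be the normal subgroup of $G$ generated by involutions. For any field $F$, the group $\PGL_2(F)$ is generated by the maps $x\mapsto a/x$ and $x\mapsto b-x$. So if $K=F(x)$, then $T$ contains $\PGL_2(F)$. In particular $T$ contains the elementary and the diagonal matrices, hence $\PGL_{n+1}(\k)$.

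\section{Models and links}

\subsection{Divisorial valuations}

A \emph{model} is a quasi-projective variety with function field $K$. We identify its points with their local rings in $K$. Thus $X\cap Y$ is the largest common open subset of two models $X$ and $Y$. An element $\phi\in G$ acts on subrings by $(\phi^*)^{-1}$, hence on models, and it acts on valuations by $\phi(v)=v\circ\phi^*$.

For a normal model $X$, let $\Div X$ be the set of valuations of its prime divisors. Such valuations are called \emph{divisorial}. Any two of the sets $\Div X$ differ by finitely many elements, and
\[
c(\phi)=\sum_{v\in\Div P\setminus\Div\phi P}[\k(v)]-\sum_{v\in\Div\phi P\setminus\Div P}[\k(v)].
\]

\begin{lemma}\label{lem:preg}
If $\gamma\in G$ preserves $\Div P\cup\WW$ for a finite set $\WW$ of divisorial valuations, then $\gamma$ is pseudo-regularizable.
\end{lemma}

\begin{proof}
Take a normal projective model dominating $P$ on which every element of $\WW$ is a divisor. After removing finitely many divisors we get a model $Y$ with $\Div Y=\Div P\cup\WW$. Then $\gamma$ is an isomorphism in codimension one of $Y$.
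\end{proof}

Let $\xi$ be a point of codimension at least two of a smooth model $X$, with closure $Z$. We write $X_\xi$ for the blow up of $X\setminus\Sing Z$ along $Z\setminus\Sing Z$, and $e(\xi)$ for the valuation of the exceptional divisor. Then $X_\xi$ is smooth, $\Div X_\xi=\Div X\sqcup\{e(\xi)\}$, and $e(\xi)$ depends only on the local ring $\xi$.

\subsection{Links}

\begin{definition}
A \emph{link} from a smooth model $X$ to a smooth model $Y$ is a pair of finite sets $C\subset X$, $C'\subset Y$ of points of codimension two such that
\[
\Div X\cup e(C)=\Div Y\cup e(C').
\]
Its \emph{type} is $\sum_{\xi\in C'}[\k(\xi)]-\sum_{\xi\in C}[\k(\xi)]\in\Z[\Bir_{n-2}/\k]$. An element $\psi\in G$ is \emph{simple of type $\tau$} if there is a link of type $\tau$ from $P$ to $\psi P$.
\end{definition}

If $\xi\in C$ lies on $Y$, then $e(\xi)\notin\Div Y$, so $\xi\in C'$. Points common to $C$ and $C'$ can be deleted without changing the type, and we always delete them. Thus
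\begin{equation}\label{eq:disjoint}
C\cap Y=\emptyset,\qquad C'\cap X=\emptyset.
\end{equation}
Let $\psi$ be simple of type $\tau$. Then $\psi^{-1}$ is simple of type $-\tau$, and $g\psi g'$ is simple of type $\tau$ for $g,g'\in\PGL_{n+1}(\k)$. Moreover
\begin{equation}\label{eq:ctau}
c(\psi)=[\P^1]\cdot\tau .
\end{equation}

\begin{lemma}\label{lem:compose}
Let $(C_1,C_1')$ be a link from $X$ to $Y$ and $(C_2,C_2')$ a link from $Y$ to $Z$. If $C_1'\subset Z$ and $C_2\subset X$, then $(C_1\cup C_2,C_1'\cup C_2')$ is a link from $X$ to $Z$, and the types add.
\end{lemma}

\begin{proof}
Both $\Div X\cup e(C_1\cup C_2)$ and $\Div Z\cup e(C_1'\cup C_2')$ are equal to $\Div Y\cup e(C_1')\cup e(C_2)$. The unions $C_1\cup C_2$ and $C_1'\cup C_2'$ are disjoint by \eqref{eq:disjoint}.
\end{proof}

Fix $p\in P(\k)$ and affine coordinates $y=(y_1,\dots,y_n)$ centered at $p$. Let $U\subset\PGL_{n+1}(\k)$ be the group of maps $y\mapsto y/(1+\ell(y))$, with $\ell$ linear.

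\begin{lemma}\label{lem:general}
Let $Y$ be a model isomorphic to a product of projective spaces, and consider links from $X$ to $Y$ and from $Y$ to $Z$ of types $\tau_1$ and $\tau_2$. For general $g$ in the product of the projective linear groups acting on $Y$, there is a link of type $\tau_1+\tau_2$ from $X$ to $gZ$. If $Y=P$ and $p\in X\cap Z$, the same holds for general $g\in U$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:compose} it suffices to have $g^{-1}C_1'\subset Y\cap Z$ and $gC_2\subset X\cap Y$. The first claim follows because $Y$ is homogeneous. In the second claim $p\notin C_1'\cup C_2$ by \eqref{eq:disjoint}. The orbit of a geometric point $x\ne p$ under the algebraic group $U$ is the line through $p$ and $x$ with $p$ removed. So it meets every open neighborhood of $p$.
\end{proof}

Applying this to $\psi_1^{-1}P$, $P$, $\psi_2P$ we obtain the following. If $\psi_1,\psi_2$ are simple of types $\tau_1,\tau_2$, then
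\begin{equation}\label{eq:product}
\psi_1g\psi_2g^{-1}\ \text{ is simple of type }\ \tau_1+\tau_2
\end{equation}
for general $g\in\PGL_{n+1}(\k)$. If both maps preserve the local ring $\OO_p$, this also holds for general $g\in U$.

\subsection{Tangency at a point}

For $d\ge2$, let $G_d\subset G$ be the group of elements preserving $\OO_p$ and acting trivially on $\OO_p/\m_p^d$.

\begin{lemma}\label{lem:jets}
If $\psi$ is simple of type $\tau$, then for every $d\ge2$ the coset $\psi T$ contains an element of $G_d$ which is simple of type $\tau$.
\end{lemma}

\begin{proof}
The map $\psi$ is a local isomorphism at some $\k$-point. Composing it on both sides with linear maps settles the case $d=2$.

Assume that $\psi\in G_d$. Taking the terms of degree $d$ of $\psi^*y_j-y_j$ embeds $G_d/G_{d+1}$ into a $\k$-vector space. Conjugation by $U\subset G_2$ acts trivially on this quotient. Conjugations by homotheties act as multiplications by the elements of $M=(\k^*)^{d-1}$, the group of $(d-1)$-th powers.

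The subring of $\k$ generated by $M$ is a field, because $a^{-1}=a^{d-2}(a^{-1})^{d-1}$. Choose $\mu\in M$ with $\mu\ne1$, and write $(1-\mu)^{-1}=\sum n_i\mu_i$ with $n_i\in\Z$ and $\mu_i\in M$. Expanding $1-\sum n_i(\mu_i-\mu\mu_i)=0$, we find signs $\epsilon_j=\pm1$ and elements $\nu_j\in M$ with
\[
\sum\epsilon_j=1,\qquad \sum\epsilon_j\nu_j=0 .
\]
Let $\psi_j$ be the conjugate of $\psi^{\epsilon_j}$ by a homothety acting as $\nu_j$, and let $u_j\in U$ be successively general. Then $\prod_ju_j\psi_ju_j^{-1}$ lies in $G_{d+1}\cap\psi T$. It is simple of type $\tau$ by \eqref{eq:product}.
\end{proof}

\section{Reduction to simple maps}\label{sec:reduction}

\begin{theorem}\label{thm:simple}
If $\chr\k=0$ or $n\le3$, then every coset of $T$ in $G$ contains a simple element.
\end{theorem}

The hypothesis is used only through the following statement. It is due to Hironaka \cite{Hi} in characteristic zero, and to Abhyankar \cite{Ab} in dimension at most three; see \cite[Proposition 2.11]{BW} for threefolds over perfect fields.

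\begin{itemize}
\item[(R)] A rational map from a smooth projective $n$-fold to a projective variety becomes a morphism after a sequence of blow ups with smooth centers.
\end{itemize}

\subsection{Standard models}

\begin{definition}
Let $Y$ be a smooth model, $\Sigma\subset Y$ a finite set and $\Omega\subset Y$ a dense open subset. A link $(C,C')$ from $Y$ to $Y'$ is a \emph{$(\Sigma,\Omega)$-link} if $\Sigma\subset Y'$ and $C\subset\Omega$. We call $Y$ \emph{standard} if for all $\Sigma$ and $\Omega$ there is a $(\Sigma,\Omega)$-link from $Y$ to $\theta P$ for some $\theta\in T$.
\end{definition}

The model $P$ is standard. Big open subsets and $T$-translates of standard models are standard. When checking the definition we may shrink $\Omega$ and enlarge $\Sigma$. Since $Y\cap Y'$ is open, we may also assume that $\Sigma$ consists of closed points.

\begin{lemma}\label{lem:standard}
If for all $\Sigma$ and $\Omega$ there is a $(\Sigma,\Omega)$-link from $Y$ to a standard model, then $Y$ is standard.
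\end{lemma}

\begin{proof}
Let $(C,C')$ be such a link, from $Y$ to $Y'$. By Lemma \ref{lem:compose} we can compose it with a $(\Sigma\cup C',\Omega\cap Y')$-link from $Y'$ to some $\theta P$.
\end{proof}

By a \emph{$\P^1$-bundle} we mean the projectivization of a vector bundle of rank two.

\begin{lemma}\label{lem:bundle}
Let $Y$ be a model which is a $\P^1$-bundle $\pi:Y\to S$ over a smooth quasi-projective variety. For all $\Sigma$ and $\Omega$, there is a birational map $Y\dashrightarrow S\times\P^1$ over $S$ which gives a $(\Sigma,\Omega)$-link.
\end{lemma}

\begin{proof}
Let $W$ be a finite-dimensional space of sections of a line bundle $\OO_S(1)$ which embeds $S$. Write $Y=\P(\EE)$ with $\EE=\pi_*\OO_Y(1)$. After twisting, $\EE(-1)$ is generated by a finite-dimensional space of sections $W'$. Take general sections $s_1,s_2\in W\cdot W'$ of $\EE$.

The open set where $s_1\neq0$ is big, and the linear system $W\cdot(s_1\wedge W')$ embeds it. By Bertini's theorem the divisor $\Delta=\{s_1\wedge s_2=0\}$ is reduced. It also avoids $\pi(\Sigma)$. The map $[s_1:s_2]:Y\dashrightarrow S\times\P^1$ is an isomorphism over $S\setminus\Delta$. Over a generic point of $\Delta$, with uniformizer $\varpi$, it has the form $x\mapsto\varpi x$ in suitable coordinates. So there it blows up one point of codimension two and blows down the fiber to a point of codimension two. This gives a link.

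The points blown up are generic points of $\{s_1=s_2=0\}\subset Y$. They lie in $\Omega$, because $s_1,s_2$ are general members of a base point free linear system on $Y$.
\end{proof}

Choose general linear subspaces $\Lambda_i=\{\ell_i=\ell_i'=0\}\subset P$ of codimension two, for $1\le i\le n-1$. They are transversal, so blowing them up successively gives the smooth variety
\[
\Gamma=\{s_i\ell_i+s_i'\ell_i'=0\text{ for all }i\}\subset P\times(\P^1)^{n-1}.
\]
The fibers of $\pi:\Gamma\to(\P^1)^{n-1}$ are linear subspaces of $P$. Let $S$ be the open set over which they are lines. It is big, since $\Gamma$ is irreducible of dimension $n$. Then $V=\pi^{-1}(S)$ is a $\P^1$-bundle over $S$.

The group $\Pic\Gamma$ is generated by the hyperplane class of $P$ and by pullbacks under $\pi$. Hence a prime divisor of $\Gamma$ which does not dominate $(\P^1)^{n-1}$ is the pullback of a divisor. It follows that $V$ is big in $\Gamma$. Writing $\lambda_i$ for the generic point of $\Lambda_i$, we get
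\begin{equation}\label{eq:V}
\Div V=\Div P\cup\{e(\lambda_1),\dots,e(\lambda_{n-1})\}.
\end{equation}

\begin{lemma}\label{lem:lines}
There is a link from $P$ to a model isomorphic to $(\P^1)^n$. Every model which is a $\P^1$-bundle over a big open subset of $S$, with projection birationally equal to $\pi$, is standard.
\end{lemma}

\begin{proof}
Compose the link \eqref{eq:V} with an $(\emptyset,V\cap P)$-link given by Lemma \ref{lem:bundle}. We obtain a link from $P$ to $S\times\P^1$, hence to a model $R=(\P^1)^{n-1}\times\P^1$. Reverse this link and translate it by a general element of $\PGL_2(\k)^n\subset T$. This shows that $R$ is standard. The other trivial bundles over $(\P^1)^{n-1}$ with projection $\pi$ are translates of $R$ by $\PGL_2(\k(S))\subset T$. Now apply Lemmas \ref{lem:bundle} and \ref{lem:standard}.
\end{proof}

\subsection{Blow ups of standard models}

\begin{proposition}\label{prop:blowup}
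If $Y$ is standard and $\xi\in Y$ has codimension $r\ge2$, then $Y_\xi$ is standard.
\end{proposition}

\begin{proof}
Let $Z$ be the closure of $\xi$. Fix a dense open subset $\Omega\subset Y\setminus Z$ and a finite set $\Sigma$ of closed points of $Y_\xi$, at least one of which lies on the exceptional divisor. Let $\Sigma_0\subset Y\setminus\Sing Z$ be the image of $\Sigma$. By Lemma \ref{lem:standard} it suffices to find a $(\Sigma,\Omega)$-link from $Y_\xi$ to a standard model.

\emph{The case $r=2$.} A $(\Sigma_0,\Omega)$-link from $Y$ to $\theta P$ is also a $(\Sigma,\Omega)$-link from $Y_\xi$ to $(\theta P)_\xi$, because $\xi\in Y\cap\theta P$. So we may assume that $Y=P$.

Replace $V$ by its translate under a general element of $\PGL_{n+1}(\k)$. Lemma \ref{lem:lines} still holds, and now $\Sigma_0\subset V$ and $\lambda_i\in\Omega$. For each geometric point $\sigma$ of $\Sigma_0$, the fiber $L_\sigma$ of $\pi$ through $\sigma$ is a general line through $\sigma$. Since $\dim Z=n-2$, we have:
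\begin{itemize}
\item if $\sigma\notin Z$, then $L_\sigma\cap Z=\emptyset$;
\item if $\sigma\in Z$, then $L_\sigma\cap Z$ is the reduced point $\sigma$, and the normal direction to $Z$ given by $L_\sigma$ is not a point of $\Sigma$.
\end{itemize}
Let $\widetilde Z$ be the closure of $\xi$ in $V$. It is proper over $S$, and its geometric fibers over $\pi(\Sigma_0)$ are empty or reduced points. So $\widetilde Z\to S$ is a closed immersion over a neighborhood of $\pi(\Sigma_0)$. In particular $\widetilde Z$ is birational to a prime divisor $D\subset S$. There is therefore a big open subset $S'\supset\pi(\Sigma_0)$ of $S$ over which $D$ is smooth and $\widetilde Z\to D$ is an isomorphism.

Over $S'$, perform the elementary transformation of $V$ along $\widetilde Z$. It blows up $\widetilde Z$, and then blows down the strict transform of $\pi^{-1}(D)$ to a smooth subvariety of codimension two, with generic point $\eta$. The result is a $\P^1$-bundle $V'\to S'$, which is standard by Lemma \ref{lem:lines}. By the two properties above, the contracted divisor misses $\Sigma$, so $\Sigma\subset V'$. Finally
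\[
\Div P_\xi\cup\{e(\lambda_1),\dots,e(\lambda_{n-1})\}=\Div V\cup\{e(\xi)\}=\Div V'\cup\{e(\eta)\}.
\]
This is the required link.

\emph{The case $r\ge3$.} We use induction on $r$. We may assume that $Z$ is smooth. On an affine open set containing $\Sigma_0$, take general elements $g_1,g_2$ of a finite-dimensional space generating the ideal $I_Z$. Then $g_1$ generates $I_Z\OO_{Y_\xi}$ at the points of $\Sigma$. The scheme $\{g_1=g_2=0\}$ is smooth of codimension two at the points of $\Sigma_0\cap Z$, and it misses the other points of $\Sigma_0$.

Let $Z_2\subset Y$ be the closure of its component containing $Z$, with generic point $\zeta$. Our linear system has no base points off $Z$, and $\dim Z\le n-3$. Hence $\zeta\in\Omega$. Remove $\Sing Z_2$ from $Y$; it contains neither $\xi$ nor a point of $\Sigma_0$.

The model $Y_\zeta$ is standard by the first case. The scheme-theoretic preimage of $Z$ in $Y_\zeta$ is a $\P^1$-bundle over $Z$, so it is smooth and irreducible of codimension $r-1$. Its blow up $Y'$ is standard by induction. Now $Y'$ is the blow up of the ideal $I_ZI_{Z_2}$. So it is also the blow up of $Y_\xi$ along the strict transform of $Z_2$, which misses $\Sigma$. Thus $(\{\zeta\},\emptyset)$ is a $(\Sigma,\Omega)$-link from $Y_\xi$ to $Y'$.
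\end{proof}

\subsection{Proof of Theorem \ref{thm:simple}}

A \emph{tower} over a smooth model $X$ is a model obtained from $X$ by finitely many operations $Y\mapsto Y_\xi$.

Let $v\notin\Div X$ be a divisorial valuation with a center $\xi_0$ on $X=X_0$. Put $X_{j+1}=(X_j)_{\xi_j}$, and let $\xi_{j+1}$ be the center of $v$ on $X_{j+1}$. By a lemma of Zariski \cite[Lemma 2.45]{KM}, this process stops with $v=e(\xi_m)$ for some $m$. We call $e(\xi_0),\dots,e(\xi_{m-1})$ the \emph{ancestors} of $v$ over $X$.

\begin{lemma}\label{lem:tower}
Let $\WW$ be a finite set of such valuations which contains the ancestors over $X$ of its elements. Then there is a tower $Y$ over $X$ with $\Div Y=\Div X\cup\WW$.
\end{lemma}

\begin{proof}
Among the centers of the elements of $\WW$, choose a point $\xi$ of largest codimension. Then $e(\xi)\in\WW$, and every other center lies outside the closure of $\xi$. So every element of $\WW\setminus\{e(\xi)\}$ has a center on $X_\xi$. Its ancestors over $X_\xi$ are its ancestors over $X$ other than $e(\xi)$. We conclude by induction on $|\WW|$.
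\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:simple}]
Let $\phi\in G$. By (R) there is a projective tower $X$ over $P$ which dominates $\phi P$. Let $\delta(v)\in\Z_{\ge0}$ be the discrepancy of a divisorial valuation $v$ over $\phi P$.

Suppose that a smooth model $Y$ has a birational morphism to $\phi P$, and that $\xi\in Y$ has codimension $r\ge2$. Then
\[
\delta(e(\xi))=r-1+\ord_\xi K_{Y/\phi P},
\]
and the divisor $K_{Y/\phi P}$ is effective. So $\delta(e(\xi))$ is larger than the discrepancy of any divisor of $Y$ through $\xi$. It follows that the ancestors of a valuation, over $\phi P$ or over $X$, have strictly smaller positive discrepancy.

Start with the finite set $\Div X\setminus\Div\phi P$, and repeatedly add the ancestors of its elements over $\phi P$ and over $X$. Each valuation has finitely many ancestors and $\delta$ decreases, so we reach a finite set $\WW$. Apply Lemma \ref{lem:tower} to $\WW\setminus\Div X$ over $X$, and to $\WW$ over $\phi P$. We get towers $Y_1$ over $P$ and $Y_2$ over $\phi P$ with
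\[
\Div Y_1=\Div\phi P\cup\WW=\Div Y_2 .
\]
By Proposition \ref{prop:blowup}, the models $Y_1$ and $\phi^{-1}Y_2$ are standard.

Choose an $(\emptyset,Y_1\cap Y_2)$-link $(C,C')$ from $Y_1$ to $\theta_1P$, with $\theta_1\in T$. Then $(C',C)$ is a link from $\theta_1P$ to $Y_2$. Next choose a $(C,Y_2\cap\theta_1P)$-link from $Y_2$ to $\phi\theta_2P$, with $\theta_2\in T$. By Lemma \ref{lem:compose} these two links compose. Hence $\theta_1^{-1}\phi\theta_2$ is simple.
\end{proof}

\section{Pseudo-automorphisms from mutations}\label{sec:mutations}

The following result holds in all dimensions over any infinite perfect field.

\begin{theorem}\label{thm:closing}
If $\psi$ is simple of type $0$, then the coset $\psi T$ contains a pseudo-regularizable element.
\end{theorem}

\subsection{Valuations centered at $p$}

Put $z=1/y_1$ and $x_j=y_j/y_1$ for $j\ge2$. These are affine coordinates on a chart of $P$, and $p$ is the point at infinity of the $z$-axis. Put $x_1=z-x_2^2$, and let $\T=\{x_1\cdots x_n\ne0\}$ in this chart. It is a torus, on which we use the coordinates $t_1,\dots,t_n$ defined by
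\[
x_1=t_1t_2(t_3\cdots t_n)^2,\qquad x_2=t_1^{-1}t_2^{-2}(t_3\cdots t_n)^{-2},\qquad x_j=t_j\quad(j\ge3).
\]
Let $R_i=\k[t_j^{\pm1}:j\ne i]$, with fraction field $F_i$. For an irreducible element $Q\in R_i$, taken up to units, and for $m\in\Z$, define a valuation by
\[
v_{i,Q,m}\Big(\sum_ah_at_i^a\Big)=\min_a\big(\ord_Q(h_a)+ma\big),\qquad h_a\in F_i .
\]
The \emph{mutation} $\mu_{i,f}\in T$, for $f\in F_i^*$, is the map $t_i\mapsto ft_i$ which fixes the other coordinates. It satisfies
\begin{equation}\label{eq:shift}
\mu_{i,f}(v_{i,Q,m})=v_{i,Q,m+\ord_Qf}.
\end{equation}
Since $v_{i,Q,0}\in\Div\T$, all these valuations are divisorial. Put
\[
B_i=\{v_{i,Q,m}:m\ne0\},\qquad B=B_1\sqcup\dots\sqcup B_n .
\]

\begin{lemma}\label{lem:B}
Let $v=v_{i,Q,m}\in B$.
\begin{enumerate}
\item If $\gamma\in G$ satisfies $v(\gamma^*t_j/t_j-1)\ge2$ for all $j$, then $\gamma(v)=v$.
\item The valuation $v$ is centered at $p$, and it is fixed by $G_{12}$.
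\item For $g\in K^*$ we have $|v(g)|\le c_g|m|$, with a constant $c_g$ independent of $v$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) For $g\in R_i$ we have $v(\gamma^*g-g)\ge2$. So $v(\gamma^*g/g-1)>0$ if $g=Q$ or if $g$ is prime to $Q$. By multiplicativity this holds for all $g\in F_i^*$, and it holds for $t_i$. The formula defining $v$ now gives $v(\gamma^*h-h)>v(h)$ for every nonzero $h\in F_i[t_i]$. Hence $v\circ\gamma^*=v$.

(2) Let $(\alpha,\beta)$ be $(1,1)$, $(1,2)$ or $(2,2)$ according as $i=1$, $i=2$ or $i\ge3$. Then
\begin{equation}\label{eq:values}
v(x_1)=\alpha m,\qquad v(x_2)=-\beta m,\qquad v(x_j)=\delta_{ij}m\quad(j\ge3).
\end{equation}
So $v(z)=-2\beta m$ if $m>0$, and $v(z)=\alpha m$ if $m<0$. Put $y_0=y_1-y_2^2=x_1/z^2$. The values $v(y_j)/|m|$ are
\[
\begin{array}{c|cccc}
&y_0&y_1&y_2&y_j\ (j\ge3)\\ \hline
m>0&\alpha+4\beta&2\beta&\beta&2\beta+\delta_{ij}\\
m<0&\alpha&\alpha&\alpha+\beta&\alpha-\delta_{ij}
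\end{array}
\]
and they all lie between $1$ and $10$. Thus $v$ is centered at $p$, with $v(\m_p)\ge|m|$. For $\gamma\in G_{12}$ we get $v(\gamma^*y_j/y_j-1)\ge2$ for $0\le j\le n$. The $t_j$ are Laurent monomials in $y_0,\dots,y_n$, so (1) applies.

(3) We may assume that $g$ is a Laurent polynomial. The orders $\ord_Q$ of its nonzero coefficients are bounded independently of $Q$.
\end{proof}

\subsection{Admissible mutations}

Let $\partial=\Div P\setminus\Div\T$, a finite set. We call $\mu_{i,f}$ \emph{admissible} if it fixes every element of $\partial$ and every element of $B_j$ for $j\ne i$. Let $H\subset T$ be the group generated by the admissible mutations.

\begin{lemma}\label{lem:commutator}
For every $\kappa\in[H,H]$ there is a finite set $B_0\subset B$ such that $\kappa$ preserves $\Div P\cup B_0$.
\end{lemma}

\begin{proof}
The set $\Div\T$ consists of the valuations $v_{i,Q,0}$ and of the valuations given by the irreducible elements of $F_i[t_i^{\pm1}]$. The mutation $\mu_{i,f}$ permutes the latter. By \eqref{eq:shift} it therefore preserves $\Div\T\cup B_i$. So $H$ preserves $\Div P\cup B$.

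Write $B=I\times\Z_{>0}$, where $I$ is the set of triples $(i,Q,\text{sign of }m)$ and the second coordinate is $|m|$. Consider the elements $\gamma\in G$ for which there is a finitely supported function $s_\gamma:I\to\Z$ such that
\[
\gamma(\iota,l)=(\iota,l+s_\gamma(\iota))\quad\text{for all but finitely many }(\iota,l)\in B.
\]
They form a group, and $\gamma\mapsto s_\gamma$ is a homomorphism to an abelian group. This group contains $H$ by \eqref{eq:shift}. Hence $s_\kappa=0$, so $\kappa$ fixes every element of $B$ outside a finite set $B_0$. Since $\kappa$ preserves $\Div P\cup B$, it preserves $\Div P\cup B_0$.
\end{proof}

\begin{lemma}\label{lem:approx}
Let $\Sigma\subset\T$ be a finite set of points of codimension two, and let $f\in F_i^*$ be a unit at these points. There is $\tilde f\in F_i^*$, a unit with the same residue as $f$ at each point of $\Sigma$, such that $\mu_{i,\tilde f}$ is admissible.
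\end{lemma}

\begin{proof}
We may assume that $f\neq1$. The points of $\Sigma$ have dimension $n-2$, so some nonzero $h\in R_i$ vanishes at all of them. Let $q$ be a general linear combination of the $t_j^{\pm1}$ with $j\ne i$, and put
\[
\tilde f=1+\frac{f-1}{1+hq^M}.
\]
This function has the right residues. We show that $\mu=\mu_{i,\tilde f}$ is admissible for $M\gg0$.

Let $v=v_{j,Q,m}\in B_j$ with $j\ne i$. Then $v(q)=-|m|$. By Lemma \ref{lem:B}(3), for $M$ large and independent of $v$,
\[
v(\tilde f-1)=v(f-1)-v(h)+M|m|\ge2 .
\]
So $\mu$ fixes $v$ by Lemma \ref{lem:B}(1).

Let $v\in\partial$. The vector $(v(x_1),\dots,v(x_n))$ is a standard basis vector or $(-2,-1,\dots,-1)$. It is not of the form \eqref{eq:values} for any $m$, so $v(t_j)\ne0$ for some $j\ne i$. Hence $v(q)<0$, and $v(\tilde f-1)\to\infty$ as $M\to\infty$. The valuation ring $\OO_v$ is a localization of a finitely generated algebra $\k[g_1,\dots,g_s]$. Rational functions are continuous for the $v$-adic topology, so $v(\mu^*g_l-g_l)>0$ for all $l$ when $M\gg0$. Then $\mu^*\OO_v\subset\OO_v$. Equality holds, because a discrete valuation ring is a maximal proper subring of its fraction field.
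\end{proof}

\subsection{Transitivity}

\begin{lemma}\label{lem:transitive}
Let $(\xi_1,\dots,\xi_s)$ and $(\xi_1',\dots,\xi_s')$ be two sequences of distinct points of codimension two of $\T$, with $\k(\xi_l)\simeq\k(\xi_l')$ over $\k$. Some element of $H$ sends the local ring $\xi_l$ to $\xi_l'$ for every $l$.
\end{lemma}

\begin{proof}
Put $L_l=\k(\xi_l)$ and $A=\prod L_l$. Say that a family of elements \emph{generates} $A$ if $A$ is the total ring of fractions of the $\k$-algebra they generate. The two sequences of points are given by generating tuples $a,a'\in(A^*)^n$, namely the values of $t_1,\dots,t_n$.

A \emph{move} multiplies one entry $a_i$ by $g/g'$, where $g,g'\in A^*$ are polynomials in the other entries. Moves are reversible. By Lemma \ref{lem:approx}, each move is realized by an admissible mutation which is a local isomorphism at the points in question. So it suffices to connect $a$ and $a'$ by moves. Note that if the entries other than $a_i$ generate $A$, then a move can replace $a_i$ by any unit.

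Call a family of $n-2$ elements \emph{separating} if their differentials form a basis of each $\Omega_{L_l/\k}$. These spaces have dimension $n-2$, as $\k$ is perfect. A separating family generates a subfield of $A$ over which $A$ is finite \'etale.

\emph{Step 1: we may assume that $(a_3,\dots,a_n)$ is separating.} Suppose that this fails in $L_l$. Then in $\Omega_{L_l/\k}$ some $da_j$ with $j\ge3$ is a combination of the others with index at least $3$. Also, some $da_i$ with $i\le2$ is outside the span of $da_3,\dots,da_n$. Replace $a_j$ by $a_j(1+\lambda a_i)$ for general $\lambda\in\k$. The rank of $da_3,\dots,da_n$ increases in $L_l$. By semicontinuity it does not drop in the other factors. We repeat this until the family is separating.

\emph{Step 2: we may also assume that $(a_2,\dots,a_n)$ generates $A$.} Let $F=\k(a_3,\dots,a_n)$. The pair $(a_1,a_2)$ separates the finitely many $F$-homomorphisms $A\to\overline F$. So does the pair $(a_2,a_1a_2)$, and hence so does $a_2(1+\lambda a_1)$ for general $\lambda$. Replace $a_2$ by this element.

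\emph{Step 3.} Apply Steps 1 and 2 to both $a$ and $a'$. We choose $b_1,\dots,b_{n-1}\in A^*$ successively so that the following hold, for $a$ and also for $a'$:
\begin{itemize}
\item[$(*_i)$] $(b_1,\dots,b_i,a_{i+2},\dots,a_n)$ generates $A$;
\item[$(**_i)$] if $i\le n-2$, then $(b_1,\dots,b_i,a_{i+3},\dots,a_n)$ is separating.
\end{itemize}
They hold for $i=0$. Assume $(**_{i-1})$. Then $(*_i)$ asks that $b_i$ avoid the finitely many proper subalgebras of a finite \'etale algebra. Condition $(**_i)$ asks that $db_i$ avoid a hyperplane in each $\Omega_{L_l/\k}$. Being a unit means avoiding the maximal ideals. In total we exclude finitely many proper $\k$-subspaces of $A$, so $b_i$ exists.

By $(*_{i-1})$ we can replace $a_i$ by $b_i$, for $i=1,\dots,n-1$ in turn, and finally $a_n$ by $1$. The same moves apply to $a'$. Both tuples are thus connected to $(b_1,\dots,b_{n-1},1)$.
\end{proof}

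\begin{proof}[Proof of Theorem \ref{thm:closing}]
By Lemma \ref{lem:jets} we may assume that $\psi\in G_{12}$. Write a link of type $0$ from $P$ to $\psi P$ as $(C,\psi D)$, with $C,D\subset P$. Thus
\begin{equation}\label{eq:psi}
\psi\big(\Div P\cup e(D)\big)=\Div P\cup e(C),
\end{equation}
and some bijection $C\to D$ preserves the isomorphism classes of the residue fields. By \eqref{eq:disjoint}, $p\notin C\cup D$. The stabilizer of $p$ in $\PGL_{n+1}$ normalizes $G_{12}$ and is transitive on $P\setminus\{p\}$. After conjugating $\psi$ by a general element of this stabilizer, we have $C\cup D\subset\T$.

Enlarge $C\cup D$ to a finite set $\Sigma$ by adding, for each residue field which occurs, two new points of $\T$ with that residue field. General translates by $\T(\k)$ provide such points. Let $\Pi$ be the group of permutations of $\Sigma$ preserving the isomorphism classes of residue fields. It is a product of symmetric groups. Thanks to the new points, some element of $\Pi$ sends $C$ to $D$ and is even in each factor. This element lies in $[\Pi,\Pi]$.

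By Lemma \ref{lem:transitive}, every element of $\Pi$ is induced by an element of $H$. So there is $\kappa\in[H,H]$ with $\kappa(C)=D$, and therefore $\kappa(e(C))=e(D)$. Let $B_0$ be as in Lemma \ref{lem:commutator}. By Lemma \ref{lem:B}(2), $\psi$ fixes every element of $B_0$. Together with \eqref{eq:psi} this gives
\[
\kappa\psi\big(\Div P\cup e(D)\cup B_0\big)=\kappa\big(\Div P\cup e(C)\cup B_0\big)=\Div P\cup e(D)\cup B_0 .
\]
By Lemma \ref{lem:preg}, the element $\kappa\psi\in\psi T$ is pseudo-regularizable.
\end{proof}

\section{Applications to Cremona groups}

We first recall the standard cases of birational cancellation.

\begin{lemma}\label{lem:cancel}
Multiplication by $[\P^1]$ is injective on $\Z[\Bir_d/\k]$ if $d\le1$, or if $d=2$ and $\k$ is algebraically closed of characteristic zero.
\end{lemma}

\begin{proof}
Let $Z$ and $Z'$ be smooth projective of dimension $d$, with $Z\times\P^1$ birational to $Z'\times\P^1$. We must show that $Z$ and $Z'$ are birational. The birational map identifies their fields of constants. This settles $d=0$, and it lets us assume that both are geometrically integral.

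If $d=1$, the two curves have the same genus. If it is positive, the map $Z\times\P^1\dashrightarrow Z'$ factors through $Z$, and conversely. If it is zero, the conics $Z$ and $Z'$ split the same Brauer classes, so they are isomorphic.

If $d=2$, the two surfaces have the same maximal rationally connected quotient $M$. By the classification of surfaces, both are birational to $M\times\P^{2-\dim M}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:kernel}]
(1) Let $c(\phi)=0$. By Theorem \ref{thm:simple}, the coset $\phi T$ contains a simple element $\psi$, of type $\tau$ say. As $c(T)=0$, equation \eqref{eq:ctau} gives $[\P^1]\cdot\tau=0$. So $\tau=0$ by Lemma \ref{lem:cancel}, and we apply Theorem \ref{thm:closing}. The inclusion $N_n(\k)\subset\Ker(c)$ is \cite[Lemma 4.3]{LS}.

(2) By Theorem \ref{thm:simple}, two elements of $G/T$ have simple representatives $\psi_1,\psi_2$. By \eqref{eq:product}, the commutator $\psi_1\psi_2\psi_1^{-1}\psi_2^{-1}$ is congruent modulo $T$ to a simple element of type $0$. It lies in $N_n(\k)$ by Theorem \ref{thm:closing}.

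(3) Involutions remain involutions after taking the product with $\id_{\P^1}$. So we may assume that $\phi$ is simple, of type $\tau$. Put $Y=\P^n\times\P^1$ and $\Phi=\phi\times\id$. Multiplying the link of $\phi$ by $\P^1$ gives a link from $Y$ to $\Phi Y$ of type $[\P^1]\cdot\tau=c(\phi)=0$.

By Lemma \ref{lem:lines}, both $Y$ and $\P^{n+1}$ admit links to models isomorphic to $(\P^1)^{n+1}$. By Lemma \ref{lem:general} there is then a model $P'\simeq\P^{n+1}$ of the function field of $Y$ with a link from $P'$ to $Y$, of type $\tau_0$ say. Apply Lemma \ref{lem:general} twice more. For suitable $g,g'\in\PGL_{n+1}(\k)\times\PGL_2(\k)$ we can compose links
\[
P'\longrightarrow Y\longrightarrow g\Phi Y\longrightarrow g\Phi g'P'
\]
of types $\tau_0$, $0$ and $-\tau_0$. So $g\Phi g'$ is simple of type $0$ with respect to $P'$. By Theorem \ref{thm:closing} it lies in $N_{n+1}(\k)$, and so does $\Phi$.
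\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Part (1) follows from Theorem \ref{thm:kernel}(1) and Proposition \ref{prop:vanishing} below. The equivalence in part (2) follows from Theorem \ref{thm:kernel}(1) if $n\le3$. If $n\ge4$, both conditions fail, since $c\ne0$ by \cite[Theorem 1.2]{LS2}. The last assertion follows from this, from part (1), and from the Noether--Castelnuovo theorem.
\end{proof}

\begin{corollary}\label{cor:quotient}
In the cases of Theorem \ref{thm:kernel}(1), the group $\Cr_n(\k)/N_n(\k)$ is free abelian, and every homomorphism on $\Cr_n(\k)$ which kills the pseudo-regularizable elements factors through the image of $c$. In particular the homomorphism of \cite[Theorem 1.1]{GLU} has the same kernel as $c$. The rank of the quotient is the cardinality of $\k$ if $n=3$ and $\k$ is a number field, or if $n=4$ and $\k=\C$.
\end{corollary}

\begin{proof}
The quotient is the image of $c$, a subgroup of a free abelian group. The homomorphism of \cite{GLU} kills $N_n(\k)$, and $c$ factors through it. The statement on ranks follows from \cite[Corollary 4.5]{LS}, whose surjections factor through $c$.
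\end{proof}

\begin{remark}\label{rem:limits}
Assuming (R), our proof of $N_n(\k)=\Ker(c)$ needs only the injectivity of multiplication by $[\P^1]$ on $\Z[\Bir_{n-2}/\k]$. This injectivity fails in large dimension, because stably birational varieties need not be birational. We do not know whether the equality itself can fail. By Theorem \ref{thm:kernel}(3), in characteristic zero any such failure disappears after adding one variable.
\end{remark}

\appendix

\section{Vanishing of the motivic invariant in dimension three}

For algebraically closed fields of characteristic zero, the next statement is \cite[Proposition 2.6]{LS}. We adapt the argument given there to the other fields we need.

\begin{proposition}\label{prop:vanishing}
If $\k$ is algebraically closed or $\k=\R$, then $c(\Cr_3(\k))=0$.
\end{proposition}

We use the following results of Benoist and Wittenberg \cite[\S2.1, Proposition 2.3, Corollary 2.8, Lemmas 2.9 and 2.10]{BW}. A smooth projective rational threefold $X$ over a perfect field has a principally polarized intermediate Jacobian $JX$, with $JX(\overline\k)=\CH^2(X_{\overline\k})_\alg$ as Galois modules. A birational morphism $f:W\to X$ of such threefolds gives a polarized decomposition $JW\simeq JX\times\Ker f_*$. If $f$ is a smooth blow up, the second factor is the Jacobian of the center when this is a curve, and is zero otherwise. A principally polarized abelian variety is uniquely the product of its indecomposable factors, and the Jacobian of a connected curve is zero or indecomposable.

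\begin{proof}
\emph{Algebraically closed fields.} By Theorem \ref{thm:simple} it suffices to treat a simple map $\psi$, with link $(C,C')$. Blow up closed points of $P$ until the curves in $C$ are smooth and disjoint, and then blow up these curves. Call the result $X$. Construct $X'$ from $\psi P$ and $C'$ in the same way. Every valuation lying in just one of $\Div X$ and $\Div X'$ has a rational residue field.

By (R), some smooth projective $W$ has birational morphisms $f$ and $f'$ to $X$ and $X'$. Let $j_i:E_i\to W$ be resolutions of the $f$-exceptional divisors. We claim that, in $\CH^2(W)_\alg$,
\begin{equation}\label{eq:kerf}
\Ker f_*=\sum_ij_{i*}\Pic^0(E_i).
\end{equation}
Both sides are divisible groups. The image of the right side under $f_*$ lies in the finitely generated group of cycle classes supported on the image of the exceptional locus, so it is zero. Conversely, a class in $\Ker f_*$ vanishes off the exceptional locus, so it lies in $\sum j_{i*}\Pic(E_i)$. The quotient of this group by the right side is finitely generated, so $\Ker f_*$ maps to zero in it. This proves the claim.

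Rational surfaces contribute nothing to \eqref{eq:kerf}. Hence $\Ker f_*=\Ker f'_*$, and so $JX\simeq JX'$ as polarized varieties. By the Torelli theorem, $C$ and $C'$ contain the same curves of positive genus, counted with multiplicity. The class group of a normal model $Y$ with $\Div Y=\Div P\cup e(C)$ has rank $1+|C|$, and likewise rank $1+|C'|$. So the numbers of rational curves agree as well, and $c(\psi)=0$.

\emph{The field $\R$.} Factor $\phi\in\Cr_3(\R)$ into blow ups and blow downs of smooth projective threefolds along smooth connected centers \cite{AKMW}. Then $c(\phi)$ is the signed sum of the classes of the exceptional divisors \cite[Proposition 2.3]{LS}.

Call an indecomposable factor $A$ of $JX$ \emph{twisted} if the composition
\[
\big(\CH^2(X_\C)/\CH^2(X_\C)_\alg\big)^{\mathrm{Gal}(\C/\R)}\to H^1(\R,JX)\to H^1(\R,A)
\]
of the connecting map and the projection is nonzero. Blowing up a curve $Z$ adds the direct summand $\Pic(Z_\C)$ to $\CH^2(X_\C)$, and blowing up a point adds a summand with no algebraically trivial classes. So the old factors keep their status. If $Z$ is geometrically connected of genus one, the new factor is twisted exactly when $Z(\R)=\emptyset$.

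The new factor and its status determine $Z$ whenever the components of $Z_\C$ have positive genus. If $Z_\C$ is disconnected, this is the Torelli theorem over $\C$. If it is connected of genus at least two, this is Serre's form of that theorem \cite{Se}. In genus one it holds because $H^1(\R,A)$ has order at most two. Consequently the centers of positive genus cancel, and
\[
c(\phi)=[\P^1]\cdot\big(a[\P^1_\R]+b[Q]+d[\P^1_\C]\big),
\]
where $Q$ is the conic without real points.

Comparing Picard ranks over $\R$ and over $\C$ gives $a+b+d=0$ and $a+b+2d=0$. Finally consider the total Betti number of the real locus with coefficients in $\Z/2$. A blow up with center $Z$ of codimension $r$ increases it by $r-1$ times that of $Z(\R)$. Hence $2a=0$, and $a=b=d=0$.
\end{proof}

\end{document}
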